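\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\newcommand{\p}{\mathbb{P}}
\newcommand{\q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\Lb}{\mathbb{L}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\cof}{\mathrm{cof}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\res}{\upharpoonright}
\newcommand{\sect}[1]{\par\bigskip\refstepcounter{section}%
\addcontentsline{toc}{section}{\thesection. #1}%
\textbf{\S\ \thesection. #1}\par\nopagebreak\bigskip}

\begin{document}

\title[Mitchell's theorem at many cardinals]{Mitchell's Theorem at All Double Successors of Regular Cardinals}
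\author{Claude}
\date{Autonomous unpublished manuscript}


\thanks{2020 \emph{Mathematics Subject Classification:} Primary 03E35; Secondary 03E05, 03E55.}

\thanks{\emph{Key words and phrases.} Approachability ideal, greatly Mahlo cardinal, strong genericity, approximation property.}

\begin{abstract}
We prove that it is consistent that for every infinite regular cardinal $\mu$, the approachability ideal $I[\mu^{++}]$ contains no stationary subset of $\mu^{++} \cap \cof(\mu^+)$. This statement is equiconsistent with a proper class of greatly Mahlo cardinals. In particular, Mitchell's theorem can hold at $\omega_2$ and $\omega_3$ together. We also obtain it at the successor of a weakly inaccessible cardinal and at the double successor of a singular cardinal.
\end{abstract}

\maketitle

\tableofcontents

\begin{center}
\textbf{Introduction}
\end{center}

\bigskip

Let $\lambda$ be a regular uncountable cardinal, and let $\vec a = \langle a_j : j < \lambda^+ \rangle$ be a sequence of bounded subsets of $\lambda^+$. A limit ordinal $\delta < \lambda^+$ is \emph{approachable} with respect to $\vec a$ if it has a cofinal subset of order type $\cf(\delta)$ whose proper initial segments all occur among the $a_j$ with $j < \delta$. A set belongs to the approachability ideal $I[\lambda^+]$ if, apart from a nonstationary set, its members are approachable with respect to a single sequence. By a theorem of Shelah \cite{shelah}, the ideal always contains $\lambda^+ \cap \cof(<\!\lambda)$. So it is as small as possible exactly when the following holds:
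\begin{center}
$\M(\lambda)$: \quad no stationary subset of $\lambda^+ \cap \cof(\lambda)$ belongs to $I[\lambda^+]$.
\end{center}

Mitchell \cite{mitchell} obtained $\M(\omega_1)$ from a greatly Mahlo cardinal, and remarked that his method gives $\M(\mu^+)$ for any one prescribed regular $\mu$. Gilton and Krueger \cite{gk} derived his theorem from a general theory of side conditions. Both proofs use a square sequence which survives into the final model, so that $\omega_3 \in I[\omega_3]$ there and $\M(\omega_2)$ fails. Mohammadpour and Veli\v ckovi\'c \cite{mv} gave a proof without square, and from two supercompact cardinals they combined $\M(\omega_1)$ with strong tree properties at $\omega_2$ and $\omega_3$. The problem of obtaining $\M(\omega_1)$ and $\M(\omega_2)$ together is raised in the last section of \cite{mitchell} and again in \cite{mv}, and to our knowledge it has remained open. What was known at successive cardinals is the weaker statement $\kappa \notin I[\kappa]$, which Unger \cite{unger} obtained for all regular $\kappa$ in $[\aleph_2,\aleph_{\omega^2+3}]$.

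We solve this problem for the whole range of Mitchell's theorem at once, and determine the consistency strength.

\begin{thmA}
In each of the following pairs, the two statements are equiconsistent over ZFC.
\begin{enumerate}
\item $\M(\mu^+)$ holds for every infinite regular cardinal $\mu$; there is a proper class of greatly Mahlo cardinals.
\item $\M(\omega_n)$ holds for all $1 \le n < \omega$; there are infinitely many greatly Mahlo cardinals.
\item For a given $n \ge 1$: $\M(\omega_1),\ldots,\M(\omega_n)$ hold; there are $n$ greatly Mahlo cardinals.
\end{enumerate}
\end{thmA}

The method also reaches the other two kinds of regular cardinals $\lambda$.

\begin{thmB}
\begin{enumerate}
\item Relative to a greatly Mahlo cardinal, it is consistent that $\M(\lambda)$ holds for a weakly inaccessible $\lambda$.
\item Relative to a supercompact cardinal with a greatly Mahlo cardinal above it, it is consistent that $\M(\nu^+)$ holds for a singular strong limit $\nu$.
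\end{enumerate}
\end{thmB}

In the model for Theorem A(1) there are no weakly inaccessible cardinals, so $\M(\lambda)$ holds for every regular uncountable $\lambda$ which is not the successor of a singular cardinal. We do not know whether this exception can be removed. Since $\M(\lambda)$ implies $\lambda^{<\lambda} > \lambda^+$, removing it would make the singular cardinal hypothesis fail at every singular strong limit, which requires much more than greatly Mahlo cardinals.

\bigskip

The proof does not use countable models as side conditions. To obtain $\M(\lambda)$ with $\kappa = \lambda^+$, we add $\kappa^+$ many clubs in $\kappa$ by a poset which is a projection of the product of a $\lambda$-c.c.\ poset and a $\lambda$-closed poset. Such posets combine well with each other. The difficulty lies in the approximation property. Different coordinates of the closed part may consult different Cohen coordinates, and we need two Cohen conditions which all of these coordinates can tell apart. If $\lambda$ is Mahlo, an Easton product of Cohen forcings below $\lambda$ provides them. The cardinal $\lambda$ is then collapsed to a successor by the forcing for the preceding cardinal. Part I develops the forcing at one cardinal, and Part II puts the cardinals together.

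Several ingredients come from earlier work. Adding clubs through a hierarchy of stationary sets of inaccessibles, and using strongly generic conditions, are ideas of Mitchell \cite{mitchell}; see also \cite[Sections 3 and 14--16]{gk}. Describing a club by points and gaps goes back to Baumgartner \cite{baumgartner}, and adding local generics in advance to serve as master conditions is a device found, for example, in Jech and Woodin \cite{jw}. The analysis by terms is that of Mitchell \cite{mitchellold} and Abraham \cite{abraham}. The proof of Proposition \ref{approx} follows the pattern of arguments of Mitchell \cite{mitchellapprox} and Unger \cite{ungerfrag} for the approximation property of Hamkins \cite{hamkins}. Section \ref{seclift} is related to the work of Cox and Krueger \cite{ck} on quotients of strongly proper forcings.

\bigskip

We fix a ground model $V$. All other models are generic extensions of $V$. A poset is \emph{$\lambda$-closed} if descending sequences of length less than $\lambda$ have lower bounds, and similarly for \emph{$\lambda$-directed closed}. Both $\lambda$-closed and $\lambda$-c.c.\ posets preserve stationary subsets of $\lambda$. We use Easton's lemma: if $\mathbb B$ is $\lambda$-c.c.\ and $\T$ is $\lambda$-closed, then every sequence of length less than $\lambda$ of ground model elements which is added by $\mathbb B \times \T$ is added by $\mathbb B$. A pair $W_0 \subseteq W$ has the \emph{$\lambda$-approximation property} if a set $X \in W$ which is a subset of a member of $W_0$ belongs to $W_0$ whenever $X \cap z \in W_0$ for all $z \in W_0$ of size less than $\lambda$ in $W_0$.

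\part{The forcing at one cardinal}

\sect{Cohen coordinates}

We begin with the $\lambda$-c.c.\ part of the forcing.

\begin{notation}
Until the end of Section \ref{secground}, $\mu < \lambda < \kappa$ are infinite regular cardinals of $V$, where $\lambda$ is Mahlo and $\kappa$ is inaccessible, and $\theta > \kappa$ is an ordinal.
\end{notation}

\begin{definition}
For a set of ordinals $u \in V$, let $\A_u = \A(\mu,\lambda,u)$ be the poset, defined in $V$, of partial functions $a : [\mu,\lambda) \times u \to 2$ such that $|\dom(a) \cap (\nu \times u)| < \nu$ for every inaccessible $\nu \in (\mu,\lambda]$. It is ordered by reverse inclusion.
\end{definition}

We write $a \res v$ for the restriction of $a$ to $\lambda \times v$. For $v \subseteq u$ we have $\A_u \cong \A_v \times \A_{u \setminus v}$. Hence a statement about $\A_v$-names is forced by $a$ iff it is forced by $a \res v$. Also, the product of two posets of the form $\A_u$ is again of this form.

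\begin{lemma}\label{cohen}
The following hold in any model in which $\lambda$ is Mahlo and which has the same sequences of ordinals of length less than $\lambda$ as $V$.
\begin{enumerate}
\item $\A_u$ is $\mu$-directed closed and $\lambda$-Knaster.
\item Let $a \in \A_u$, $\epsilon < 2$, and $X \subseteq u$ with $|X| < \lambda$. For all large enough $j < \lambda$, extending $a$ by the value $\epsilon$ on $\{j\} \times X$ gives a condition.
\item If $\alpha \in (\mu,\lambda]$ is Mahlo, then $\A_u$ preserves the regularity of $\alpha$ and the stationary subsets of $\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Closure is clear. Given conditions $a_\nu$ for $\nu < \lambda$, list the members of $u$ which they mention as $\zeta_j$ for $j < \lambda$, and let $R_\nu := \nu \times \{\zeta_j : j < \nu\}$. For inaccessible $\nu > \mu$, the set $\dom(a_\nu) \cap R_\nu$ is contained in $R_{\nu'}$ for some $\nu' < \nu$. By Fodor's lemma, the restriction of $a_\nu$ to $R_\nu$ is constant on a stationary set. Thin out this set so that $\dom(a_\nu) \subseteq R_{\nu'}$ whenever $\nu < \nu'$ belong to it. The remaining conditions are pairwise compatible.

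(2) Take $j \ge \mu$ above $|a| + |X|$ and above all first coordinates in $\dom(a)$.

(3) Splitting the first coordinate at $\alpha$ factors $\A_u$ as the product of an $\alpha$-closed poset and $\A(\mu,\alpha,u)$. After forcing with the former, the latter is $\alpha$-Knaster by (1).
\end{proof}

\sect{Systems of branches}

The next definition specifies which Cohen coordinates each part of the forcing may consult. Systems will be constructed in Section \ref{secground}.

\begin{definition}
A \emph{system} consists of sets $S_\xi \subseteq (\lambda,\kappa)$ for $\kappa \le \xi < \theta$, and sets $u_{\xi,\alpha} \in V$ for $\alpha \in S_\xi \cup \{\kappa\}$, such that:
\begin{enumerate}
\item $u_{\xi,\kappa} = \xi+1$; and if $\alpha \in S_\xi$, then $\alpha$ is inaccessible in $V$, $\xi \in u_{\xi,\alpha} \subseteq \xi+1$, $u_{\xi,\alpha} \cap \kappa = \alpha$, and $|u_{\xi,\alpha}|^V = \alpha$;
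\item $u_{\xi,\alpha}$ increases with $\alpha$, and if $\alpha \in S_\xi \cup \{\kappa\}$ is a limit point of $S_\xi$, then $u_{\xi,\alpha} = \bigcup \{ u_{\xi,\beta} : \beta \in S_\xi \cap \alpha \}$;
\item if $\alpha \in S_\xi$ and $\eta \in u_{\xi,\alpha} \setminus \kappa$, then $\alpha \in S_\eta$ and $u_{\eta,\alpha} = u_{\xi,\alpha} \cap (\eta+1)$.
\end{enumerate}
The system is \emph{good in} a model $U$ if it belongs to $U$ and:
\begin{enumerate}
\item[(4)] $U$ has the same sequences of ordinals of length less than $\lambda$ as $V$, and $\lambda$ is Mahlo in $U$;
\item[(5)] in $U$, the members of each $S_\xi \cup \{\kappa\}$ are regular, and $S_\xi$ is stationary in $\kappa$;
\item[(6)] if $\alpha \in S_\xi$ and $\eta \in u_{\xi,\alpha} \cap [\kappa,\xi)$, then $S_\eta \cap \alpha$ is stationary in $\alpha$ in $U$.
\end{enumerate}
\end{definition}

The system itself need not belong to $V$, although each $u_{\xi,\alpha}$ does. Fix a system.

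\begin{definition}
A \emph{node} is a pair $n = (\xi,\alpha)$ with $\kappa \le \xi < \theta$ and $\alpha \in S_\xi \cup \{\kappa\}$. Its \emph{height} is $\alpha$, and $u_n := u_{\xi,\alpha}$. A \emph{branch of height $\alpha$} is a set $v \subseteq \theta$ in $V$ such that $v \cap \kappa = \alpha$ and, for every $\xi \in v \setminus \kappa$, $(\xi,\alpha)$ is a node with $u_{\xi,\alpha} = v \cap (\xi+1)$. These nodes are said to \emph{lie on} $v$. A node $n$ is \emph{inside} $v$ if $u_n \subseteq v$.
\end{definition}

Each $u_n$ is a branch, and the branches of height $\kappa$ are the ordinals in $[\kappa,\theta]$. The intersection of a branch with such an ordinal is a branch. A node $(\xi,\beta)$ is inside $v$ iff $\xi \in v$ and $\beta$ is at most the height of $v$.

\sect{The forcing poset}

Every node $(\xi,\alpha)$ will receive a generic subset of $S_\xi \cap \alpha$. If $\beta$ enters this set, then its part below $\beta$ is the generic set of the node $(\xi,\beta)$. We first describe partial information of this kind for a single $\xi$.

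An \emph{atom} is either a \emph{point}, that is, an ordinal below $\kappa$, or a \emph{gap}, that is, an interval $(\gamma',\gamma]$ with $\gamma' < \gamma < \kappa$. A point $\gamma$ or a gap $(\gamma',\gamma]$ is \emph{below} $\beta$ if $\gamma < \beta$. For a set of atoms $x$, let $x \res \beta$ be the set of its members which are below $\beta$.

\begin{definition}
Let $I$ be an initial segment of $S_\xi \cup \{\kappa\}$. A \emph{$\xi$-column on $I$} is a function $k$ on $I$ such that each $k(\alpha)$ is a set of atoms below $\alpha$ whose points are in $S_\xi$, and:
\begin{enumerate}
\item[(a)] no point of $k(\alpha)$ lies in a gap of $k(\alpha)$;
\item[(b)] if $\beta$ is a point of $k(\alpha)$, then $k(\alpha) \res \beta = k(\beta)$.
\end{enumerate}
If $I$ is not mentioned, then $I = S_\xi \cup \{\kappa\}$.
\end{definition}

Note that the pointwise union of a directed family of $\xi$-columns is a $\xi$-column.

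\begin{lemma}\label{column}
Let $k$ be a $\xi$-column, and let $k'$ be a $\xi$-column on $I$ with $k(\beta) \subseteq k'(\beta)$ for all $\beta \in I$. Define $k^*(\alpha) := k'(\alpha)$ for $\alpha \in I$, and otherwise
$$
k^*(\alpha) := k(\alpha) \cup \bigcup \{ k'(\beta) : \beta \in k(\alpha) \cap I \}.
$$
Then $k^*$ is a $\xi$-column.
\end{lemma}

\begin{proof}
Let $\alpha \notin I$ and $J := k(\alpha) \cap I$. If $\beta < \beta'$ are in $J$, then $\beta \in k(\beta') \subseteq k'(\beta')$, so $k'(\beta') \res \beta = k'(\beta)$. Since also $k(\alpha) \res \beta = k(\beta) \subseteq k'(\beta)$, we have $k^*(\alpha) \res \beta = k'(\beta)$ for all $\beta \in J$.

(a) Suppose that a point $\gamma$ of $k^*(\alpha)$ lies in a gap $g$ of $k^*(\alpha)$. They are not both in $k(\alpha)$, so $\gamma$ is below some $\beta \in J$. They are not both in $k'(\beta)$, so $g$ is not below $\beta$, and therefore $\beta \in g$. But $g$ belongs to $k(\alpha)$ or to $k'(\beta')$ for some $\beta' > \beta$ in $J$, and these sets contain the point $\beta$. This is a contradiction.

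(b) Let $\gamma$ be a point of $k^*(\alpha)$. If $\gamma \le \beta$ for some $\beta \in J$, then $k^*(\alpha) \res \gamma = k'(\beta) \res \gamma = k'(\gamma) = k^*(\gamma)$. Otherwise $\gamma \in k(\alpha) \setminus I$ and $k(\gamma) \cap I = J$, and again $k^*(\alpha) \res \gamma = k^*(\gamma)$.
\end{proof}

\begin{definition}
Let $\p$ consist of the pairs $(a,t) \in V$ satisfying the following, where cardinalities are computed in $V$.
\begin{enumerate}
\item $a \in \A_\theta$, and $t$ is a function on a set of nodes, called its \emph{support}. Outside the support we put $t(n) := \emptyset$.
\item For $n = (\xi,\alpha)$ in the support, $t(n)$ is a nonempty set of fewer than $\lambda$ pairs $(b,x)$, where $b \in \A_{u_n}$ and $x$ is a gap below $\alpha$ or a point in $S_\xi \cap \alpha$. We write $\dot t(n)$ for the $\A_{u_n}$-name for the set of those $x$ with $(b,x) \in t(n)$ for some $b$ in the generic filter.
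\item For each $\alpha$, the support has fewer than $\alpha$ nodes of height $\alpha$, or none.
\item There is a set in $V$ of fewer than $\lambda$ branches such that every node of the support lies on one of them.
\item $a$ forces that for every $\xi$, the function $\alpha \mapsto \dot t(\xi,\alpha)$ is a $\xi$-column.
\end{enumerate}
Let $(a',t') \le (a,t)$ if $a \subseteq a'$ and $a'$ forces that $\dot t(n) \subseteq \dot t'(n)$ for every $n$.
\end{definition}

The poset $\p$ depends only on $V$ and the system. By (4), the function $n \mapsto u_n$ restricted to the support of a condition is in $V$, so the constructions below produce members of $V$. In these constructions, a pair whose first entry is a union of incompatible Cohen conditions is to be omitted.

For a branch $v$ and $p = (a,t)$, let $p \res v$ consist of $a \res v$ and the restriction of $t$ to the nodes inside $v$. This is a condition, and $p \le p \res v$. The map $p \mapsto p \res v$ preserves the order. Let $\p_v$ be its range. For an ordinal $\delta \in [\kappa,\theta]$, the poset $\p_\delta$ depends only on the $S_\xi$ and $u_{\xi,\alpha}$ with $\xi < \delta$.

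\begin{lemma}\label{restrict}
Suppose that $p \in \p$, $r \in \p_v$, and $r \le p \res v$. Then there is a condition $p \wedge r \le p, r$ with $(p \wedge r) \res v = r$. In particular, $\p_v$ is a regular suborder of $\p$. For any ordinal $\delta \in [\kappa,\theta]$, $(p \wedge r) \res \delta$ depends only on $v$, $p \res \delta$, and $r \res \delta$.
\end{lemma}

\begin{proof}
Write $p = (a_p,t_p)$ and $r = (a_r,t_r)$. Let $p \wedge r := (a_p \cup a_r,t)$, where $t(n) := t_r(n)$ if $n$ is inside $v$, and for any other node $n = (\xi,\alpha)$,
$$
t(n) := t_p(n) \cup \{ (c \cup b,x) : (c,\beta) \in t_p(n), \ (b,x) \in t_r(\xi,\beta) \}.
$$
For $\xi \in v$, the condition $a_p \cup a_r$ forces that the $\xi$-column of $t$ arises from those of $t_p$ and $t_r$ as in Lemma \ref{column}, where $I$ consists of the heights which are at most that of $v$. For $\xi \notin v$ it is the column of $t_p$. The support of $t$ is contained in the union of the two given supports, so $p \wedge r$ is a condition. The other assertions can be read off from the formula.
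\end{proof}

A \emph{term} is a function $t$ with $(\emptyset,t) \in \p$. Let $\T$ be the set of terms, ordered as in $\p$.

\begin{lemma}\label{convert}
Let $t$ be a term and $(a,t') \le (\emptyset,t)$. Then there is a term $t^* \le t$ with $(a,t^*) \le (a,t')$.
\end{lemma}

\begin{proof}
For $n = (\xi,\alpha)$, let
\begin{align*}
t^*(n) := t(n) &\cup \{ ((a \res u_n) \cup b, x) : (b,x) \in t'(n) \} \\
&\cup \{ (c \cup (a \res u_{\xi,\beta}) \cup b, x) : (c,\beta) \in t(n), \ (b,x) \in t'(\xi,\beta) \}.
\end{align*}
Let $A$ be any generic filter on $\A_\theta$, and fix $\xi$. The set $I := \{ \beta : a \res u_{\xi,\beta} \in A \}$ is an initial segment of $S_\xi \cup \{\kappa\}$. Let $k$ and $k'$ be the interpretations of $\dot t(\xi,\cdot)$ and of $\dot t'(\xi,\cdot) \res I$. Now $a$ forces that $\dot t'(\xi,\cdot)$ is a column containing $\dot t(\xi,\cdot)$, and the part of this statement about heights at most $\beta$ is already forced by $a \res u_{\xi,\beta}$. So $k$ and $k'$ satisfy the assumptions of Lemma \ref{column}, and $\dot t^*(\xi,\cdot)$ is interpreted as $k^*$. Thus $t^*$ is a term below $t$. If $a \in A$, then $I$ is everything and $k^* = k'$.
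\end{proof}

\begin{lemma}\label{closed}
The identity is a projection from $\A_\theta \times \T$ to $\p$. In any model with the same sequences of ordinals of length less than $\lambda$ as $V$, $\T$ is $\lambda$-closed and $\p$ is $\mu$-directed closed.
\end{lemma}

\begin{proof}
The first statement is Lemma \ref{convert}. For the second, take unions in each coordinate.
\end{proof}

The next lemma is the reason for the choice of $\A_\theta$ and for clause (4) in the definition of $\p$.

\begin{lemma}[Mixing lemma]\label{mix}
Let $v$ be a branch and $t$ a term. Suppose that $p^0, p^1 \le (\emptyset,t)$ and $p^0 \res v = p^1 \res v$. Then there are a term $t^{**} \le t$ and $b^0, b^1 \in \A_\theta$ such that $b^0 \res v = b^1 \res v$ and $(b^\epsilon,t^{**}) \le p^\epsilon$ for $\epsilon < 2$.
\end{lemma}

\begin{proof}
Write $p^\epsilon = (a^\epsilon,t^\epsilon)$. Cover the support of $t^0$ by fewer than $\lambda$ branches, and let $X$ be the set of ordinals $\min(w \setminus v)$, where $w \not\subseteq v$ is one of them. If $n$ lies on $w$, then $u_n$ is an initial segment of $w$. So $X$ meets $u_n$ for every $n$ in the support of $t^0$ which is not inside $v$.

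By Lemma \ref{cohen}(2), fix one large $j$ and let $b^\epsilon$ extend $a^\epsilon$ by the value $\epsilon$ on $\{j\} \times X$. Then $b^0 \res v = b^1 \res v$, and $b^0 \res u_n$ is incompatible with $b^1$ for every $n$ as above.

Let $t^* \le t$ be given by the proof of Lemma \ref{convert} applied to $(b^0,t^0)$. We claim that $(b^1,t^1) \le (\emptyset,t^*)$. Work in a generic extension by a filter containing $b^1$. An atom of $\dot t^*(n)$ which is not in $\dot t(n)$ comes from $\dot t^0(m)$, where $b^0 \res u_m$ is in the filter, and either $m = n$ or $m$ is the node given by a point of $\dot t(n)$. Such an $m$ must be inside $v$, so $t^0(m) = t^1(m)$. Since $\dot t(n) \subseteq \dot t^1(n)$, property (b) of columns gives $\dot t^1(m) \subseteq \dot t^1(n)$. This proves the claim.

Now apply Lemma \ref{convert} to $t^*$ and $(b^1,t^1)$ to get $t^{**} \le t^*$.
\end{proof}

We also need a version of Mitchell's collapse \cite{mitchellold}, which we present in the same format.

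\begin{definition}
Let $\E = \E(\mu,\lambda,\kappa)$ consist of the pairs $(a,t) \in V$ such that $a \in \A_\kappa$, $t$ is a function on a subset of $(\lambda,\kappa)$ of size less than $\lambda$, each $t(\gamma)$ is a set of fewer than $\lambda$ pairs $(b,x)$ with $b \in \A_{\gamma+1}$ and $x \in \lambda \times \gamma$, and $a$ forces that each $\dot t(\gamma)$ is a function. The order and the terms are defined as for $\p$. For $\delta \le \kappa$, let $(a,t) \res \delta := (a \res \delta, t \res \delta)$, and let $\E_\delta$ be the set of these restrictions.
\end{definition}

Lemmas \ref{restrict}--\ref{mix} hold for $\E$, with ordinals $\delta \le \kappa$ as the branches and $u_\gamma := \gamma+1$. The proofs are the same with everything about points deleted, and in the mixing lemma we take $X = \{\delta\}$. By density, $\E_{\gamma+1}$ adds a surjection from $\lambda$ onto $\gamma$ for each $\gamma \in (\lambda,\kappa)$.

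\sect{Strong genericity and cardinal preservation}

The results of this section will be applied in several different models, and we state them accordingly.

\begin{lemma}\label{cc}
\begin{enumerate}
\item Let $\kappa < \delta \le \theta$, where $(\sigma^{<\kappa})^V < \delta$ for all $\sigma < \delta$. Then $\p_\delta$ is $\delta$-c.c.\ in any model containing it in which $\kappa$ and $\delta$ are regular.
\item Let $\delta \in (\lambda,\kappa]$ be inaccessible in $V$. Then $\E_\delta$ is $\delta$-c.c.\ in any model in which $\lambda$ and $\delta$ are regular.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $p_\sigma \in \p_\delta$ for $\sigma < \delta$. Conditions mention fewer than $\kappa$ ordinals. So if $\sigma > \kappa$ has cofinality $\kappa$, then $p_\sigma \res \sigma \in \p_{\sigma'}$ for some $\sigma' < \sigma$. As $|\p_{\sigma'}| < \delta$, Fodor's lemma makes $p_\sigma \res \sigma$ constant on a stationary set. Choose $\sigma < \tau$ in this set with $p_\sigma \in \p_\tau$. Then $p_\sigma \le p_\tau \res \tau$, so $p_\sigma$ and $p_\tau$ are compatible. The proof of (2) is the same, with $\lambda$ in place of $\kappa$.
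\end{proof}

For the rest of Part I, assume that the system is good in $U$.

\begin{notation}\label{strata}
Let $(\xi,\alpha)$ be a node such that $S_\xi \cap \alpha$ is unbounded in $\alpha$. Let $w := u_{\xi,\alpha}$, and for $\beta \in S_\xi \cap \alpha$, let $v_\beta := u_{\xi,\beta}$. For $r \in \p_{v_\beta}$, obtain $r^\uparrow \in \p_w$ by moving the value at each node $(\eta,\beta)$ to the node $(\eta,\alpha)$. Let $\Sb_\beta$ be the range of this map, and let $s \mapsto s^\downarrow$ be its inverse. A condition $(a,t) \in \p_w$ is \emph{$\beta$-linked} if $a$ forces that $\beta \in \dot t(\eta,\alpha)$ for all $\eta \in v_\beta \setminus \kappa$.
\end{notation}

The map $r \mapsto r^\uparrow$ is an isomorphism of $\p_{v_\beta}$ with $\Sb_\beta$. Extensions of $\beta$-linked conditions are $\beta$-linked. The next lemma says that they are strongly $\Sb_\beta$-generic in the sense of \cite{mitchell}.

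\begin{lemma}\label{linked}
\begin{enumerate}
\item The sets $\Sb_\beta$ increase with $\beta$, $|\Sb_\beta| \le \beta$, and their union is $\p_w$. If $\gamma \in S_\xi \cap \alpha$ is a limit point of $S_\xi$, then $\Sb_\gamma = \bigcup_{\beta < \gamma} \Sb_\beta$.
\item Every member of $\Sb_\beta$ has a $\beta$-linked extension.
\item Let $q$ be $\beta$-linked and $r := (q \res v_\beta)^\uparrow$. Then $q \le r$, and for every $s \le r$ in $\Sb_\beta$, the condition $q \wedge s^\downarrow$ extends both $q$ and $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A condition in $\p_w$ belongs to $\Sb_\beta$ iff its support has fewer than $\beta$ nodes of height $\alpha$ and every ordinal which it mentions, other than $\alpha$ as a height, is in $v_\beta$. So the sets increase. A condition in $\p_{v_\gamma}$ mentions fewer than $\gamma$ ordinals, and a condition in $\p_w$ mentions fewer than $\alpha$. The size bound follows from the inaccessibility of $\beta$ in $V$. The rest follows from clause (2) of the definition of a system and the regularity of $\gamma$ and $\alpha$ in $U$.

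(2) Given $s \in \Sb_\beta$, write $s^\downarrow = (a,t)$. Keep $t$ on the nodes inside $v_\beta$, and give each node $(\eta,\alpha)$ with $\eta \in v_\beta \setminus \kappa$ the value $t(\eta,\beta) \cup \{(\emptyset,\beta)\}$. This uses at most $\beta$ nodes of height $\alpha$, all lying on $w$, so the result is a condition.

(3) By property (b) of columns, a $\beta$-linked condition which extends some $r' \in \p_{v_\beta}$ also extends $(r')^\uparrow$. Apply this to $q \le q \res v_\beta$ and to $q \wedge s^\downarrow \le s^\downarrow$.
\end{proof}

\begin{proposition}\label{regular}
Let $U' \supseteq U$ be a model in which $\alpha$ is regular and $S_\xi \cap \alpha$ is stationary in $\alpha$. In an extension of $U'$ by $\p_{u_{\xi,\alpha}}$, every sequence of ordinals of length less than $\alpha$ has a name in $U'$ which is a subset of $V$ of size less than $\alpha$. In particular, $\alpha$ remains regular.

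If $\kappa$ is regular, every $S_\xi$ is stationary, and $\theta$ is regular and $\p$ is $\theta$-c.c.\ in $U'$, then the same holds for $\p$ with $\alpha = \kappa$.
\end{proposition}

\begin{proof}
Let $\dot f$ name a sequence of ordinals of length $\gamma < \alpha$, and let $p$ be a condition. By Lemma \ref{linked}(1) and stationarity, there is $\beta \in S_\xi \cap \alpha$ such that $p \in \Sb_\beta$ and, for every $j < \gamma$, the set $D_j$ of members of $\Sb_\beta$ which decide $\dot f(j)$ is dense in $\Sb_\beta$. Let $q \le p$ be $\beta$-linked. By Lemma \ref{linked}(3), each $D_j$ is predense below $q$. So below $q$, $\dot f$ is equal to the name which records the decisions made by the members of $\Sb_\beta$.

For the last statement, the chain condition shows that such a sequence is added by $\p_{\xi+1}$ for some $\xi < \theta$.
\end{proof}

\begin{lemma}\label{club}
Let $G \subseteq \p$ be generic over $U$, and let $C_\xi$ be the set of $\beta$ such that $a \Vdash \beta \in \dot t(\xi,\kappa)$ for some $(a,t) \in G$. Then $C_\xi$ is an unbounded subset of $S_\xi$, and it contains each of its limit points $\gamma < \kappa$ with $\cf^V(\gamma) \ge \lambda$.
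\end{lemma}

\begin{proof}
Unboundedness follows from Lemma \ref{linked}(1,2) for the node $(\xi,\kappa)$, together with Lemma \ref{restrict}.

Suppose that $\cf^V(\gamma) \ge \lambda$ and $p = (a,t)$ forces that $\gamma \notin C_\xi$. Then $a \Vdash \gamma \notin \dot t(\xi,\kappa)$. Fix $\gamma' < \gamma$ above all points less than $\gamma$ which occur in $t(\xi,\kappa)$. Extending $a$, assume that it decides the least point $\alpha > \gamma$ of $\dot t(\xi,\kappa)$, where $\alpha := \kappa$ if there is none. Then $a \res u_{\xi,\alpha}$ forces that $\dot t(\xi,\alpha)$ has no point above $\gamma'$. Hence adding the pair $(\emptyset,(\gamma',\gamma])$ to $p \res u_{\xi,\alpha}$ at the node $(\xi,\alpha)$ gives a condition $r$. By property (b), $p \wedge r$ puts this gap at the node $(\xi,\kappa)$. So it forces that $C_\xi \cap (\gamma',\gamma] = \emptyset$.
\end{proof}

\sect{The approximation property}

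We now prove that $\E \times \p$ forces $\M(\lambda)$. An additional $\lambda$-c.c.\ factor is allowed, to accommodate the forcing at smaller cardinals.

\begin{proposition}\label{approx}
Let $\q$ be $\lambda$-c.c.\ in $U$, let $\delta < \kappa$, and let $v$ be a branch. Suppose that $H$ is generic over $U$ for $\q \times \E \times \p$, and let $H_0$ be its restriction to $\q \times \E_\delta \times \p_v$. Then $(U[H_0],U[H])$ has the $\lambda$-approximation property.
\end{proposition}

\begin{proof}
Work in $U$. Write conditions in the product as $(a,t)$, where $a \in \mathbb B := \q \times \A_\kappa \times \A_\theta$ and $t$ is the pair of remaining coordinates. Let $\pi$ be the restriction map to the smaller product, and use the same letter for the restriction map on $\mathbb B$. Lemmas \ref{restrict}--\ref{mix} apply coordinatewise.

Suppose for a contradiction that $(a_*,t_0)$ forces that $\dot X$ is a set of ordinals which is not in $U[\dot H_0]$, although its intersection with every set in $U$ of size less than $\lambda$ is. By Lemma \ref{convert}, we can assume that $t_0$ is a term.

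We claim that every $p \le (a_*,t_0)$ has extensions $p^0$ and $p^1$ with $\pi(p^0) = \pi(p^1)$ such that, for some $\zeta$, $p^0 \Vdash \zeta \in \dot X$ and $p^1 \Vdash \zeta \notin \dot X$. Take a generic $H$ containing $p$. There are two extensions of $p$ whose restrictions are in $H_0$ and which disagree about some $\zeta$, since otherwise $\dot X^H$ could be defined in $U[H_0]$. Choose a common extension of their restrictions and apply Lemma \ref{restrict} to each of them. This proves the claim.

By recursion on $j < \lambda$ we choose descending terms $t_j$, ordinals $\zeta_j$, names $\dot y_j$ for the smaller product, and $a_j^0, a_j^1 \le a_*$ with $\pi(a_j^0) = \pi(a_j^1)$, such that:
\begin{enumerate}
\item both $(a_j^0,t_{j+1})$ and $(a_j^1,t_{j+1})$ force that $\dot X \cap \{ \zeta_i : i < j \} = \dot y_j$;
\item $(a_j^0,t_{j+1}) \Vdash \zeta_j \in \dot X$ and $(a_j^1,t_{j+1}) \Vdash \zeta_j \notin \dot X$.
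\end{enumerate}
At limit stages we use the closure of the terms. Given $t_j$, extend $(a_*,t_j)$ to determine a name $\dot y_j$ as in (1), apply the claim, and then apply the mixing lemma.

The conditions $a_j^0$ and $a_j^1$ have the same $\q$-coordinate, and $\q \times (\A_\kappa \times \A_\theta)^2$ is $\lambda$-c.c.\ by Lemma \ref{cohen}(1). So there are $i < j$ such that $a_i^\epsilon$ and $a_j^\epsilon$ are compatible for both $\epsilon < 2$. Let $b^\epsilon$ be a common extension, formed by taking unions in the Cohen coordinates and the same condition in $\q$. Then $\pi(b^0,t_{j+1}) = \pi(b^1,t_{j+1})$. But $(b^0,t_{j+1})$ forces that $\zeta_i \in \dot y_j$, and $(b^1,t_{j+1})$ forces that $\zeta_i \notin \dot y_j$. Since $\dot y_j$ is a name for the smaller product, the common restriction forces both statements, which is impossible.
\end{proof}

\begin{thm}\label{onestep}
Assume that the system is good in $U$, that $\theta$ is regular in $U$, and that $(\sigma^{<\kappa})^V < \theta$ for all $\sigma < \theta$. Let $\q$ be $\lambda$-c.c.\ in $U$, and let $W = U[Q \times E \times G]$ be an extension by $\q \times \E \times \p$. Then the following hold in $W$.
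\begin{enumerate}
\item The cardinals $\lambda$, $\kappa$, and $\theta$ are regular, and $\kappa = \lambda^+$. Every set of ordinals of size less than $\lambda$ is covered by a set in $V$ of size less than $\lambda$.
\item Let $\langle y_j : j < \kappa \rangle$ be a sequence of subsets of $V$ of size less than $\lambda$. There is a club $D \subseteq \kappa$ such that every $\delta \in D \cap \cof(\lambda)$ is inaccessible in $V$, and there is a model $W_\delta \supseteq V[E \cap \E_\delta]$ such that $\delta$ is regular in $W_\delta$, $y_j \in W_\delta$ for all $j < \delta$, and $(W_\delta,W)$ has the $\lambda$-approximation property.
\item $\M(\lambda)$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) By Lemma \ref{closed} and Easton's lemma, sequences of length less than $\lambda$ of elements of $U$ are added by the $\lambda$-c.c.\ poset $\q \times \A_\kappa \times \A_\theta$. This gives the regularity of $\lambda$ and the covering statement. By Lemma \ref{cc}(2) in $U[Q]$, the poset $\q \times \E$ is $\kappa$-c.c., so the sets $S_\xi$ remain stationary in $U[Q \times E]$. By Lemma \ref{cc}(1) and Proposition \ref{regular} in that model, $\theta$ and $\kappa$ are regular in $W$. The poset $\E$ collapses the cardinals between $\lambda$ and $\kappa$.

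(2) By the same analysis, for each $j$ there is $Z_j \subseteq \theta$ of size less than $\lambda$ such that $y_j$ is added by $\q \times \A_{Z_j \cap \kappa} \times \A_{Z_j}$. Fix $\tau \in [\kappa,\theta)$ above all of the $Z_j$. Let $D$ be a club of limit points $\delta$ of $C_{\tau+1}$ such that $\tau \in u_{\tau+1,\beta}$ for some $\beta \in S_{\tau+1} \cap \delta$, and for every $j < \delta$ there is $\beta \in S_\tau \cap \delta$ with $Z_j \subseteq u_{\tau,\beta}$.

Let $\delta \in D$ have cofinality $\lambda$. By Lemma \ref{club}, $\delta \in S_{\tau+1}$. Since $\tau \in u_{\tau+1,\delta}$, we have $\delta \in S_\tau$, and $S_\tau \cap \delta$ is stationary in $\delta$ in $U$. Let $v := u_{\tau,\delta}$, and let $W_\delta$ be the intermediate extension of $U$ by $\q \times \E_\delta \times \p_v$. It contains $y_j$ for all $j < \delta$. As $\q \times \E_\delta$ is $\delta$-c.c., Proposition \ref{regular} shows that $\delta$ is regular in $W_\delta$. The approximation property holds by Proposition \ref{approx}.

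(3) Given $\vec a$, apply (2) to those $a_j$ which have size less than $\lambda$. Suppose that $\delta \in D \cap \cof(\lambda)$ is approachable, as witnessed by $c$. The intersection of $c$ with any set of size less than $\lambda$ is contained in a proper initial segment of $c$, and all of these are in $W_\delta$. So $c \in W_\delta$. This contradicts the regularity of $\delta > \lambda$ in $W_\delta$.
\end{proof}

\part{Many cardinals}

\sect{Preserving the cardinal above}\label{seclift}

The poset $\p$ adds $\theta$ many subsets of $\kappa$, and it is not $\kappa$-c.c. We must show that it does not create approachable points below $\theta$.

\begin{proposition}\label{lift}
Assume that the system is good in $U$. Let $W \supseteq U$ be a model in which $\kappa$ and $\theta$ are regular, every $S_\xi$ is stationary, and $\p$ is $\theta$-c.c. Let $\delta \in (\kappa,\theta)$ be inaccessible in $V$. Suppose that $V \subseteq W_0 \subseteq W$, $\p_\delta \in W_0$, $\delta$ is regular in $W_0$, and $(W_0,W)$ has the $\kappa$-approximation property.

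If $G \subseteq \p$ is generic over $W$, then there is no cofinal function $c : \kappa \to \delta$ in $W[G]$ such that $c \res \beta \in W_0[G \cap \p_\delta]$ for all $\beta < \kappa$.
\end{proposition}

\begin{proof}
Work in $W$. Let $\dot c$ be a name for a function from $\kappa$ to $\delta$, and suppose that $p$ forces it to be a counterexample. By the chain condition we can assume that $p \in \p_{\xi+1}$ and that $\dot c$ is a $\p_{\xi+1}$-name, where $\delta \le \xi < \theta$. We work in $\p_{\xi+1}$ and use Notation \ref{strata} for the node $(\xi,\kappa)$.

For each large enough $\beta \in S_\xi$, choose a $\beta$-linked $q_\beta \le p$ and a $\p_\delta$-name $\dot x_\beta \in W_0$ such that $q_\beta \Vdash \dot c \res \beta = \dot x_\beta$. By Lemma \ref{linked}(1) and Fodor's lemma, $(q_\beta \res v_\beta)^\uparrow$ has a constant value $r$ on a stationary set $S$. So for $\beta \in S$, $q_\beta \le r$, and $q_\beta$ is compatible with every extension of $r$ in $\Sb_\beta$.

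\bigskip

\emph{Claim 1:} If $r^0, r^1 \le r$ both decide $\dot c(j)$ and $r^0 \res \delta = r^1 \res \delta$, then they give it the same value.

Choose $\beta \in S$ above $j$ with $r^0, r^1 \in \Sb_\beta$. The conditions $q^\epsilon := q_\beta \wedge (r^\epsilon)^\downarrow$ extend $q_\beta$ and $r^\epsilon$, and by Lemma \ref{restrict} they have the same restriction to $\delta$. Each $q^\epsilon$ decides $\dot x_\beta(j)$ as $r^\epsilon$ decides $\dot c(j)$. As $\dot x_\beta$ is a $\p_\delta$-name, the two values agree.

\bigskip

Let $F$ be the set of $(s,j,\zeta) \in \p_\delta \times \kappa \times \delta$ such that some common extension of $r$ and $s$ forces that $\dot c(j) = \zeta$.

\bigskip

\emph{Claim 2:} $F \in W_0$.

Let $z \subseteq \p_\delta \times \kappa \times \delta$ be in $W_0$ and of size less than $\kappa$. Choose $\beta \in S$ above every $j$ occurring in $z$ such that each member of $F \cap z$ has a witness in $\Sb_\beta$. We show that $(s,j,\zeta) \in z$ is in $F$ iff some $s' \le s, q_\beta \res \delta$ in $\p_\delta$ forces that $\dot x_\beta(j) = \zeta$. If the triple is in $F$, then its witness in $\Sb_\beta$ has a common extension $q'$ with $q_\beta$, and $s' := q' \res \delta$ is as required. Conversely, given $s'$, the condition $q_\beta \wedge s'$ is a witness. So $F \cap z$ is definable in $W_0$, and the claim follows from the approximation property.

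\bigskip

Say that $s \in \p_\delta$ \emph{fixes $j$ at $\zeta$} if $s \le r \res \delta$ and $\zeta$ is the only ordinal with $(s,j,\zeta) \in F$. Let $Z_j$ be the set of $\zeta$ at which some condition fixes $j$. The sequence $\langle Z_j : j < \kappa \rangle$ is in $W_0$ by Claim 2. Conditions which fix $j$ at different values are incompatible, since for a common extension $s$, some extension of $r \wedge s$ decides $\dot c(j)$. By Lemma \ref{cc}(1) in $W_0$, each $Z_j$ has size less than $\delta$ there. Hence $\bigcup_{j<\kappa} Z_j$ is bounded in $\delta$.

Finally, if $r' \le r$ forces that $\dot c(j) = \zeta$, then $r' \res \delta$ fixes $j$ at $\zeta$. Indeed, if $r'' \le r, r' \res \delta$ decides $\dot c(j)$, then Claim 1 applies to $r''$ and $r' \wedge (r'' \res \delta)$. So $r$ forces that $\dot c$ is bounded in $\delta$. This is a contradiction, as $r$ is compatible with $p$.
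\end{proof}

\sect{The ground model}\label{secground}

An inaccessible cardinal $\kappa$ is \emph{greatly Mahlo} if there is a proper normal filter on $\kappa$ which contains the set of inaccessibles and is closed under the operation
$$
\mathrm{Tr}(X) := \{ \alpha < \kappa : \cf(\alpha) > \omega \text{ and } X \cap \alpha \text{ is stationary in } \alpha \}.
$$
This is equivalent to being $\kappa^+$-Mahlo; see \cite{btw}.

\begin{lemma}\label{greatly}
A greatly Mahlo cardinal $\kappa$ remains greatly Mahlo after $\kappa$-closed forcing.
\end{lemma}

\begin{proof}
An inaccessible $\kappa$ fails to be greatly Mahlo iff the empty set can be obtained from clubs and the set of inaccessibles by taking supersets, finite and diagonal intersections, and $\mathrm{Tr}$. A derivation of this kind is a well-founded object of size at most $\kappa$, and its existence is a $\Sigma^1_1$ statement over $V_\kappa$. Such a statement, if forced by a $\kappa$-closed poset, is true in the ground model: a descending $\kappa$-sequence of conditions decides a witness together with Skolem functions for it.
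\end{proof}

\begin{definition}\label{derived}
Let $\vec e = \langle e_\xi : \kappa \le \xi < \theta \rangle$, where each $e_\xi : \kappa \to \xi+1$ is a surjection. Define the \emph{system derived from $\vec e$} by recursion on $\xi$. Put $u_{\xi,\alpha} := e_\xi[\alpha]$, and let $\alpha \in (\lambda,\kappa)$ belong to $S_\xi$ if:
\begin{enumerate}
\item $\alpha$ is Mahlo in $V$, $e_\xi[\alpha] \in V$, $|e_\xi[\alpha]|^V = \alpha$, $\xi \in e_\xi[\alpha]$, and $e_\xi[\alpha] \cap \kappa = \alpha$;
\item for every $\eta \in e_\xi[\alpha] \cap [\kappa,\xi)$, we have that $\alpha \in S_\eta$, that $e_\eta[\alpha] = e_\xi[\alpha] \cap (\eta+1)$, and that $S_\eta \cap \alpha$ has a subset in $V$ which is stationary in $\alpha$ in $V$.
\end{enumerate}
\end{definition}

This is clearly a system, and its part below any $\delta$ belongs to $V[\vec e \res \delta]$.

\begin{proposition}\label{ground}
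Let $\kappa$ be greatly Mahlo in $V$. Let $V^* = V[T][K]$, where $T$ is generic for a $\kappa$-closed poset and $K$ is generic for a poset of the form $\A(\lambda,\kappa,u)$. Suppose that $V \subseteq U \subseteq V^*$ and $\vec e \in U$. Then the system derived from $\vec e$ is good in $U$, and $\kappa$ remains regular after forcing with $\E \times \p$ over $U$.
\end{proposition}

\begin{proof}
It suffices to prove goodness in $V^*$. Clause (4) holds because $V^*$ is a $\lambda$-closed extension of $V$. By Lemma \ref{cohen}(3) in $V[T]$, every Mahlo $\alpha \in (\lambda,\kappa]$ of $V$ is regular in $V^*$, and its stationary subsets in $V$ remain stationary. This gives (6) and the first half of (5).

By Lemma \ref{greatly}, fix a filter $\mathcal F$ witnessing that $\kappa$ is greatly Mahlo in $V[T]$. Since $K$ is generic for a $\kappa$-c.c.\ poset, $\mathcal F$ generates a normal filter $\mathcal F^*$ in $V^*$ which contains all clubs. We prove by induction that $S_\xi \in \mathcal F^*$.

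By the chain condition, there is a bijection $f : \kappa \to \xi+1$ in $V[T]$. Its proper initial segments are in $V$, and $f[\alpha] = e_\xi[\alpha]$ on a club. So clause (1) of Definition \ref{derived} holds on a set in $\mathcal F^*$. For $\eta \in [\kappa,\xi)$, choose $X \in \mathcal F$ with $X \subseteq S_\eta$. If $\alpha \in X \cap \mathrm{Tr}(X)$, computed in $V[T]$, then $X \cap \alpha$ is in $V$ and is stationary there. Also $e_\eta[\alpha] = e_\xi[\alpha] \cap (\eta+1)$ on a club. So for each single $\eta$, the requirements in clause (2) hold on a set in $\mathcal F^*$. By normality, $S_\xi \in \mathcal F^*$.

For the last statement, enlarge $T$ by a generic for $\Col(\kappa,\theta)$ and add a surjection $e_\theta : \kappa \to \theta+1$ to $\vec e$. The longer system is good in the new $V^*$, and $\p$ is the restriction of the associated poset to the branch $\theta$. By Lemma \ref{cc}(2), and Proposition \ref{regular} for the node $(\theta,\kappa)$, the poset $\E \times \p$ preserves the regularity of $\kappa$ over $V^*$. Hence it does so over $U$.
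\end{proof}

\sect{The final argument}

We now define the product and prove the consistency statements in Theorem A.

\begin{notation}
Let $\Omega$ be a limit ordinal and $\langle \kappa_i : i < \Omega \rangle$ an increasing sequence in $V$ such that $\kappa_0 = \omega$, each $\kappa_{i+1}$ is greatly Mahlo, and for limit $i$, $\sup_{j<i} \kappa_j$ is singular and $\kappa_i$ is its successor. At \emph{level $i$}, the parameters $(\mu,\lambda,\kappa,\theta)$ are $(\kappa_i,\kappa_{i+1},\kappa_{i+2},\kappa_{i+3})$.
\end{notation}

Let $\E^i := \E(\kappa_i,\kappa_{i+1},\kappa_{i+2})$. For $\kappa_{i+2} \le \xi < \kappa_{i+3}$, the coordinate $\xi+1$ of $\E^{i+1}$ adds a surjection $e_\xi : \kappa_{i+2} \to \xi+1$. Let $\dot\p^i$ be an $\E^{i+1}$-name for the poset $\p$ of level $i$ given by the derived system, and let $\dot\T^i$ name its poset of terms.

\begin{definition}
Let $\R^i := \E^{i+1} * \dot\p^i$. Let $\Lb^i := \Col(\kappa_i,<\!\kappa_{i+1}) \times \E^i$ if $i$ is zero or a limit, and let $\Lb^i$ be trivial otherwise. Let $\R$ be the full support product $\prod_{i<\Omega} (\Lb^i \times \R^i)$.
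\end{definition}

Each $\E^i$ occurs exactly once in $\R$. The factor $\Lb^i \times \R^i$ is $\kappa_i$-closed and has size $\kappa_{i+3}$. Fix a generic filter on $\R$, and let $E^i$ and $G^i$ be the induced filters on $\E^i$ and $\p^i$. Let $U^i$ be the extension of $V$ by $E^{i+1}$ and all factors with index greater than $i$. Thus
$$
U^i = U^{i+1}[E^{i+1} \times G^{i+1}].
$$

\begin{lemma}\label{levels}
The system of level $i$ is good in $U^i$, and $\kappa_{i+3}$ is regular in $U^i$.
\end{lemma}

\begin{proof}
Use the parameters of level $i$. By Lemma \ref{closed}, $\E^{i+1}$ is a projection of the product of $\A(\lambda,\kappa,\theta)$ and a $\kappa$-closed poset. Likewise, $\R^{i+1}$ is a projection of the product of $\A(\lambda,\kappa,\kappa_{i+4})$ and the $\kappa$-closed poset $\E^{i+2} * \dot\T^{i+1}$. All later factors are $\kappa$-closed. So $U^i$ is contained in a model $V^*$ as in Proposition \ref{ground}, and the system is good in $U^i$. The last statement of that proposition, applied at level $i+1$, shows that $\kappa_{i+3}$ is regular in $U^{i+1}[E^{i+1} \times G^{i+1}] = U^i$.
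\end{proof}

\begin{thm}\label{main}
The poset $\R$ forces that the infinite regular cardinals below $\sup_{i<\Omega} \kappa_i$ are exactly the $\kappa_i$, and that $\M(\kappa_i^+)$ holds for every $i < \Omega$.
\end{thm}

\begin{proof}
Fix $i$ and use the parameters of level $i$. We show that in the final model $\lambda$ is regular, $\kappa = \lambda^+$, $\M(\lambda)$ holds, and every set of ordinals of size less than $\lambda$ is covered by such a set in $V$.

\bigskip

\emph{Case 1:} $i$ is zero or a limit. Let $\q$ be the product of $\Col(\mu,<\!\lambda)$ and all factors with index less than $i$. The latter have a product of size less than $\lambda$, so $\q$ is $\lambda$-c.c.\ in $U^i$. The final model is the extension of $U^i$ by $\q \times \E^i \times \p^i$, and Theorem \ref{onestep} applies.

\bigskip

\emph{Case 2:} $i = h+1$. Let $\q$ be the product of $\Lb^h$ and all factors with index less than $h$, and let $Q$ be the induced filter. Let
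$$
W := U^i[Q \times E^i \times G^i] = U^h[Q].
$$
The final model is $W[G^h]$.

We first check that $\q$ is $\lambda$-c.c.\ in $U^h$, and hence in $U^i$. It is the product of a poset of size less than $\lambda$ with $\E^h$, if $h$ is not a successor, or with $\E^h * \dot\p^{h-1}$, if it is. In $U^h$, the poset $\E^h$ is $\lambda$-c.c.\ by Lemma \ref{cc}(2), and it preserves $\kappa_{h+1}$ by Easton's lemma. The last two parameters of level $h-1$ are $\kappa_{h+1}$ and $\lambda$. So $\p^{h-1}$, when present, is $\lambda$-c.c.\ in $U^h[E^h]$ by Lemma \ref{cc}(1).

Therefore Theorem \ref{onestep} applies to $W$. The last two parameters of level $h$ are $\lambda$ and $\kappa$, and both are regular in $W$. The sets $S_\xi \subseteq \lambda$ of level $h$ are stationary in $U^h$, and so in $W$. By Lemma \ref{cc} and Proposition \ref{regular}, $\p^h$ is $\kappa$-c.c.\ in $W$, and every sequence of ordinals of length less than $\lambda$ in $W[G^h]$ has a name in $W$ which is a subset of $V$ of size less than $\lambda$. Call such names \emph{small}. It follows that $\lambda$ and $\kappa$ are preserved and that the covering statement holds.

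To prove $\M(\lambda)$, let $\langle a_j : j < \kappa \rangle$ be given in $W[G^h]$. We can assume that each $a_j$ has size less than $\lambda$. Let $f_j$ be its increasing enumeration. By the $\kappa$-c.c., there is a sequence $\langle \dot y_j : j < \kappa \rangle \in W$ of small names whose interpretations include every $f_j$. Let $D$ be the club given by Theorem \ref{onestep}(2) for this sequence of names. Let $D' \subseteq D$ be a club in $W[G^h]$ such that for all $\delta \in D'$ and $j < \delta$, $f_j$ is the interpretation of a $\p^h_\delta$-name $\dot y_{j'}$ with $j' < \delta$.

Let $\delta \in D'$ have cofinality $\lambda$. It also has cofinality $\lambda$ in $W$, so we have the model $W_\delta$. The part of the system of level $h$ below $\delta$ is determined by $E^i \cap \E^i_\delta$, and hence $\p^h_\delta \in W_\delta$. Moreover, $f_j \in W_\delta[G^h \cap \p^h_\delta]$ for all $j < \delta$. If $\delta$ were approachable, the increasing enumeration of a witness would contradict Proposition \ref{lift} at level $h$, with $W_0 = W_\delta$. This completes Case 2.

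\bigskip

It remains to identify the cardinals. We have shown that each $\kappa_{i+1}$ is regular and that $\kappa_{i+2}$ is its successor. For limit $i$, the covering statements show that $\kappa_i$ has cofinality at least $\kappa_{j+1}$ for all $j < i$. As $\sup_{j<i} \kappa_j$ is singular, $\kappa_i$ remains its successor. Finally, for $i$ zero or a limit, the Levy collapse makes $\kappa_{i+1}$ the successor of $\kappa_i$.
\end{proof}

Taking $\Omega = \omega$ gives the consistency statement in Theorem A(2).

For Theorem A(3), let $\kappa_2 < \cdots < \kappa_{n+1}$ be greatly Mahlo, and let $\kappa_1 < \kappa_2$ be Mahlo, which is all that was used about $\kappa_1$. Put $\kappa_{n+2} := \kappa_{n+1}^+$ and use only the levels $i < n$. At the top level, omit $\E^n$ and choose $\vec e$ in $V$. Then $U^{n-1} = V$, and the proof is unchanged.

For Theorem A(1), suppose that there is a proper class of greatly Mahlo cardinals. Cutting the universe at the least inaccessible limit of them, if there is one, we can assume that no inaccessible cardinal is such a limit. Define $\kappa_i$ for all ordinals $i$, and let $\R$ be the class product with set support. For every limit $i$, Lemma \ref{closed} shows that $\R$ is a projection of the product of a $\kappa_{i+1}$-c.c.\ set forcing and a $\kappa_{i+1}$-closed class forcing. By Easton's argument, $\R$ preserves ZFC, and every subset of $\kappa_i$ is added by the factors with index at most $i$. So each instance of the conclusion reduces to Theorem \ref{main}.

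\sect{Limit cardinals and consistency strength}

We finish with Theorem B and the lower bounds.

\begin{proof}[Proof of Theorem B]
(1) Let $\kappa$ be greatly Mahlo, and let $\lambda < \kappa$ be a Mahlo limit of Mahlo cardinals. Put $\mu := \omega$ and $\theta := \kappa^+$, and choose $\vec e \in V$. By Proposition \ref{ground} and Theorem \ref{onestep}, with $U = V$, the poset $\E \times \p$ preserves the regularity of $\lambda$ and forces $\M(\lambda)$. Bounded subsets of $\lambda$ are added by $\A_\kappa \times \A_\theta$, which preserves the Mahlo cardinals below $\lambda$ as regular cardinals. So $\lambda$ is weakly inaccessible in the extension.

(2) By Laver \cite{laver}, we can assume that the supercompactness of $\nu$ is indestructible under $\nu$-directed closed forcing. The preparation has size $\nu$, so a greatly Mahlo $\kappa > \nu$ remains greatly Mahlo. Argue as in (1) with $\mu := \nu$, a Mahlo $\lambda \in (\nu,\kappa)$, and $\q := \Col(\nu,<\!\lambda)$. The poset $\q \times \E \times \p$ is $\nu$-directed closed, so in the extension $\nu$ is measurable and $\M(\nu^+)$ holds.

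Gitik and Krueger \cite{gitik} proved that if $\nu$ is regular, then any $\nu$-centered poset forces that the ground model ideal $I[\nu^{++}]$ generates $I[\nu^{++}]$ modulo clubs. Prikry forcing at $\nu$ is $\nu$-centered. So it preserves $\M(\nu^+)$, and it makes $\nu$ a singular strong limit.
\end{proof}

For $\lambda = \omega_1$ the next result is due to Shelah; see \cite[Theorem 13]{mitchellweak}. We include a proof since we need it for all $\lambda$. It completes the proof of Theorem A.

\begin{proposition}
If $\M(\lambda)$ holds, then $\kappa := \lambda^+$ is greatly Mahlo in $L$.
\end{proposition}

\begin{proof}
Let $\mathcal F$ be the normal filter generated by the clubs and $\kappa \cap \cof(\lambda)$. Below, $\delta$ ranges over $\kappa \cap \cof(\lambda)$. For each $\rho < \kappa$ of cofinality $\lambda$, fix a cofinal set $d_\rho \subseteq \rho$ of order type $\lambda$. For a set of ordinals $x$, let $x^\rho$ be the set of those members of $x$ whose positions in $x$ belong to $d_\rho$.

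Suppose that $\kappa$ is a successor cardinal in $L$, and let $\langle c_\gamma \rangle$ be a constructible square sequence on it. On a stationary set of $\delta$, the order type of $c_\delta$ is a fixed $\rho$. Every proper initial segment of $c_\delta^\rho$ is an initial segment of $c_\gamma^\rho$ for some $\gamma < \delta$. This contradicts $\M(\lambda)$. So $\kappa$ is inaccessible in $L$, and we can restrict attention to those $\delta$ which are cardinals in $L$. Bounded constructible subsets of such a $\delta$ are in $L_\delta$.

Suppose that stationarily many $\delta$ are singular in $L$, without loss of generality with the same $L$-cofinality $\rho$. If $c \in L$ is cofinal in $\delta$ of order type $\rho$, then the proper initial segments of $c^\rho$ have the form $x^\rho$ with $x \in L_\delta$. This again contradicts $\M(\lambda)$. So the set of $L$-inaccessibles is in $\mathcal F$.

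Now let $X \in \mathcal F \cap L$, and fix a club $C$ with $C \cap \cof(\lambda) \subseteq X$. Suppose that $\delta$ is a limit point of $C$ and that $c \in L$ is a club in $\delta$ disjoint from $X$. Then $C \cap c$ is a club in $\delta$ with no point of cofinality $\lambda$, so it has order type $\lambda$. Its proper initial segments have the form $C \cap x$ with $x \in L_\delta$. By $\M(\lambda)$, the set of such $\delta$ is nonstationary. Hence $\mathrm{Tr}(X)^L \in \mathcal F$.

It follows that every set which can be derived in $L$ as in the proof of Lemma \ref{greatly} belongs to $\mathcal F$, and so is nonempty. Thus $\kappa$ is greatly Mahlo in $L$.
\end{proof}

\end{document}
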